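\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sv}{\mathsf{v}}
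\newcommand{\CF}{\mathbbm{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\tp}{{}^{\mathrm t}}

\begin{document}

\title{\textbf{Fundamental lemmas and smooth matching for Bessel and Fourier-Jacobi periods of unitary groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the fundamental lemmas conjectured by Y.~Liu for the relative trace formulae attached to Bessel and Fourier-Jacobi periods of $\U_n\times\U_m$. They hold for all $0\le m\le n$, for the whole spherical Hecke algebra of $\GL_n$, and over every non-archimedean local field. The case $m=0$ is Flicker's fundamental lemma for Kloosterman integrals. We also prove Liu's smooth matching conjecture for all $(n,m)$ over $p$-adic fields. The proofs are local. The main step is a descent along isotropic vectors, which produces the orbital integrals of the pair $(n,m)$ from those of the pair $(n,n)$.
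\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In \cite{Liu14}, Liu set up a comparison of relative trace formulae for each pair $\U_n\times\U_m$, and conjectured the two local statements on which it rests: a fundamental lemma and the existence of smooth matching. For $n-m\le1$ the orbital integrals are of the type introduced by Jacquet and Rallis \cite{JR11}, and much is known. For $n-m\ge2$ they contain an oscillatory integral over a unipotent group, and to our knowledge both conjectures have remained open for $n\ge4$. In this paper, we prove them for all pairs $(n,m)$: the first over all non-archimedean local fields, the second over those of characteristic zero.

\medskip
\textbf{Notations.} Let $E/F$ be a separable quadratic extension of non-archimedean local fields, with conjugation $x\mapsto\bar x$, quadratic character $\eta$ and rings of integers $\fo_E$, $\fo$. Let $\varpi$ be a uniformizer of $F$ and $q=|\fo/\varpi\fo|$. We fix a nontrivial character $\psi$ of $F$, a character $\mu$ of $E^\times$ extending $\eta$, and elements $\beta_0\in F^\times$ and $\jmath,\theta\in E^\times$ with $\bar\jmath=-\jmath$ and $\theta+\bar\theta=1$. We write $\cS(X)$ for the space of locally constant functions of compact support on $X$, and $e_i$ for the standard column vectors.

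The data are \emph{unramified} if $E/F$, $\psi$, $\mu$ are unramified, $\beta_0$ and $\jmath$ are units, and $\theta\in\fo_E$. In that case $\mu=(-1)^{\val}$, and Haar measures give volume one to integral points.

\subsection{Orbital integrals}

We use one notation for the two sides of the comparison. In rank $d$ there is a \emph{linear side}, and a \emph{unitary side} for each class of non-degenerate hermitian matrices $\beta$ of size $d$:
\[
\begin{array}{c|c|c|c|c}
 &\xi^*&\widetilde G_d&G_d&Y_d\\ \hline
\text{linear}&\bar\xi&\{(g,\bar g)\mid g\in\GL_d(E)\}&\GL_d(F)&\M_{1,d}(F)\times\M_{d,1}(F)\\
\text{unitary}&\beta^{-1}\,\tp\bar\xi\beta&\U(\beta)\times\U(\beta)&\U(\beta)&\{(\tp\bar y\beta,y)\mid y\in\M_{d,1}(E)\}
\end{array}
\]
Put $X_d=\{\xi\in\M_d(E)\mid\xi\xi^*=1\}$ and $\fx_d=\{\xi\in\M_d(E)\mid\xi^*=\xi\}$. Thus $X_d$ is the symmetric space $\mathrm S_d$ or the group $\U(\beta)$. The group $\widetilde G_d$ acts on $X_d$ by $[\xi](g_1,g_2)=g_1^{-1}\xi g_2$, and contains $G_d$ diagonally. For $v=(x,y)\in Y_d$ and $g\in G_d$, let
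\[
vg=(xg,g^{-1}y),\qquad(\xi,v)g=(g^{-1}\xi g,vg),\qquad Q(v)=xy,\qquad B(v,v')=xy'+x'y .
\]
We write $\eta(g)$ for $\eta(\det g)$ on the linear side and for $1$ on a unitary side.

A point $(\xi,v)$ is \emph{regular} if $\det[x\xi^{i+j}y]_{i,j=0}^{d-1}\ne0$. Regular points on the linear and on a unitary side \emph{match} if they are conjugate under $\GL_d(E)$. Let $T(\xi,v)$ be the determinant of the matrix with rows $x,x\xi,\dots,x\xi^{d-1}$. The transfer factor on the linear side is
\[
\bt(\xi,v)=\mu\bigl(T(\xi,v)(\det\xi)^{-\lfloor d/2\rfloor}\bigr).
\]

Let $n=d+2r$. A unitary side of rank $d$ gives one of rank $n$, whose hermitian matrix has central block $\beta$, and $1$ at the remaining places of the antidiagonal. For $t\in(E^\times)^r$ and $\xi\in X_d$, let $\zeta(t,\xi)\in X_n$ be the block antidiagonal matrix with blocks $t_1,\dots,t_r,\xi,\bar t_r^{-1},\dots,\bar t_1^{-1}$, read from the upper right corner. Let $\bN_r\subset\widetilde G_n$ be the group of pairs $\bu=(u_1,u_2)$ of upper unitriangular matrices whose central $d\times d$ blocks are $1_d$. For $r\ge1$, write the central block of size $d+2$ of $u_i$ as
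\[
\begin{bmatrix}1&p_i&b_i\\&1_d&p_i'\\&&1\end{bmatrix},\qquad\text{and put}\quad\Sigma(u)=\sum_{j=1}^{r-1}(u_{j,j+1}+u_{n-j,n-j+1}).
\]
We define $\sv(\bu),l(\bu)\in Y_d$, $c(\bu)\in F$ and, for $\vep\in\{0,1\}$, a function $\Psi^\vep$ by
\begin{gather*}
\sv(\bu)=\jmath(p_2-p_1,\;p_2'-p_1'),\qquad l(\bu)=(\theta p_1+\bar\theta p_2,\;-\bar\theta p_1'-\theta p_2'),\\
c(\bu)=\jmath\bigl(b_2-b_1-(p_2-p_1)(\bar\theta p_1'+\theta p_2')\bigr),\\
\Psi^\vep(\bu,v)=\psi\bigl(\jmath(\Sigma(u_2)-\Sigma(u_1))+B(\sv(\bu),v)+\vep c(\bu)\bigr).
\end{gather*}
For $r=0$ we put $l=0$ and $\Psi^\vep=1$. The maps $\Sigma$, $\sv$, $l$ are homomorphisms, and multiplying out gives
\begin{equation}\label{cocycle}
c(\bu\bu')=c(\bu)+c(\bu')+B(\sv(\bu'),l(\bu)).
\end{equation}

In the \emph{Bessel case}, $n-m=2r+1$, we take $d=m+1$ and $\vep=0$. The unitary sides are the $\diag(\beta,\beta_0)$ with $\beta$ of size $m$. The stabilizer of $v_\circ=(\beta_0\,\tp e_d,e_d)$ in $G_d$ is $G_m$. For $f\in\cS(X_n)$ and $(\xi,v_\circ)$ regular, Liu's orbital integral is
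\begin{equation}\label{orbB}
\cO(f;t,\xi,v_\circ)=\int_{G_m}\int_{\bN_r}f([\zeta(t,\xi)]\bu g)\,\Psi^0(\bu,v_\circ)\,\eta(g)\,d\bu\,dg .
\end{equation}
In the \emph{Fourier-Jacobi case}, $n-m=2r$, we take $d=m$ and $\vep=1$. The test functions lie in $\cS(X_n)\otimes\cS(Y_m)$, and for $(\xi,v)$ regular
\begin{equation}\label{orbFJ}
\cO(f\otimes\phi;t,\xi,v)=\int_{G_m}\int_{\bN_r}f([\zeta(t,\xi)]\bu g)\,\Psi^1(\bu,v)\,\phi\bigl((v+l(\bu))g\bigr)\,\eta(g)\,d\bu\,dg .
\end{equation}

Put $\mu_n(t)=\mu(t_1\cdots t_r)^{-1}$ on the linear side when $n$ is even, and $\mu_n(t)=1$ otherwise. A test function $\varphi$ on the linear side \emph{matches} test functions $(\varphi^\beta)_\beta$ on the unitary sides if
\[
\mu_n(t)\,\bt(\xi,v)\,\cO(\varphi;t,\xi,v)=\cO(\varphi^\beta;t,\xi^\beta,v^\beta)
\]
for all $t$ and all matching points $(\xi,v)$, $(\xi^\beta,v^\beta)$.

\begin{rem}
These are the definitions of \cite[\S\S4, 5]{Liu14}, written at the normal form $\zeta(t,\xi)$ of an orbit. We do not ask that $\xi$ be semisimple. Our transfer factor equals Liu's for unramified data, and up to a constant sign in his smooth matching conjecture, where $n$ is odd.

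By \eqref{cocycle}, the formula $(\omega(\bu)\phi)(v)=\Psi^1(\bu,v)\phi(v+l(\bu))$ defines a representation of $\bN_r$. For $\theta=\frac12$ it is the generic character times Liu's Weil representation $\omega^\dag$ or $\omega^\ddag$. The explicit formulae in the first arXiv version of \cite{Liu14} omit the quadratic term of $c(\bu)$, and on the unitary side differ by factors of $2$ in the phase; we have written the phase that makes $\omega$ a representation. The parameter $\theta$ allows residue characteristic $2$.
\end{rem}

\subsection{Fundamental lemmas and smooth matching}

For unramified data, let $+$ be the unitary side with a self-dual lattice, represented by an invertible matrix over $\fo_E$, and let $-$ be the other one, if there is one. Let $\CF$ denote the characteristic function of the integral points of a space. Let $\cH$ be the spherical Hecke algebra of $\GL_n(E)$, and $\mathrm{BC}$ the standard base change map from $\cH$ to the spherical Hecke algebra of $\U_n^+$. For $h\in\cH$ and a function $f$ on $X_n$, put
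\[
(h\star f)(\xi)=\int_{\GL_n(E)}h(g)\,\mu(\det g)^{n-1}f(g^{-1}\xi\bar g)\,dg\quad\text{(linear side)},\qquad h\star f=\mathrm{BC}(h)*f\quad\text{(side $+$)}.
\]
For $n$ odd, $h\star\CF$ on the linear side is Liu's $\sigma(h)$. For $n$ even, the twist by $\mu$ is the usual one, coming from the character $\eta$ in the period over $\GL_n(F)$. It is already needed for $n=2$.

\begin{theo}[\textbf{The fundamental lemma}]\label{mainFL}
Let $F$ be any non-archimedean local field, and let the data be unramified. Let $n\ge1$, $0\le m\le n$ and $h\in\cH$.\\
(1) If $n-m$ is odd, $h\star\CF$ matches $(\varphi^+,\varphi^-)=(\mathrm{BC}(h),0)$.\\
(2) If $n-m$ is even, $(h\star\CF)\otimes\CF$ matches $(\varphi^+,\varphi^-)=(\mathrm{BC}(h)\otimes\CF,0)$.
\end{theo}

\begin{theo}[\textbf{Smooth matching}]\label{mainSM}
Let $F$ be a non-archimedean local field of characteristic zero, and let $0\le m\le n$. Every test function on the linear side matches some collection of test functions on the unitary sides, and conversely.
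\end{theo}

\begin{rem}
Theorem \ref{mainFL} contains all the fundamental lemmas conjectured in \cite{Liu14}. Part (2) is conjectured there only for the unit element. The earlier results are as follows.

For $n-m=1$, the unit case is due to Yun and Gordon \cite{Yun11} in large residue characteristic, and to Beuzart-Plessis \cite{BP21} in characteristic zero. The Hecke algebra was treated by Leslie \cite{Les23} over $p$-adic fields, by a global argument, and by Wang and Z.~Zhang \cite{WZ24} in characteristic $p>2n$. For $n=m$, Liu deduced the unit case in characteristic $p>\max\{n,2\}$ from Yun's theorem. Theorem \ref{mainSM} for $n-m\le1$ is due to W.~Zhang \cite{Zh14} and Xue \cite{Xue14}, and we use it.

For $m=0$, the fundamental lemma was proposed by Flicker \cite{Fl91} and is known for $n\le3$ by Ye, Jacquet and Mao \cite{Ye89,J92,Mao93}. Mao and Wan \cite{MW26b} name this case among those to which their method may extend. In the general Bessel case, Liu proved the vanishing half for the unit element, and W.~Zhang \cite{Zh21} proved the identity at certain special orbits. The global Gan-Gross-Prasad conjecture for $n-m\ge2$ was obtained in \cite{BPC,BLX} through Eisenstein series, which bypasses these local questions.
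\end{rem}

\begin{rem}
We do not treat archimedean smooth matching. In positive characteristic, our proof reduces smooth matching for $n-m\ge2$ to the pair $(n,n)$, but does not settle it. As in Liu's conjectures, only the Hecke algebra of the larger group acts in Theorem \ref{mainFL}; for $n-m=1$, \cite{Les23} also covers the smaller one.
\end{rem}

\subsection{Descent along isotropic vectors}

The orbital integrals of the pair $(n,n)$ are those of $G_n$ on $X_n\times Y_n$. Restricting them to anisotropic $v$ gives the pair $(n,n-1)$. We restrict instead to isotropic $v$, whose stabilizer is a Jacobi group, and take a Fourier transform along the Heisenberg group. This gives an operator from $\cS(X_n\times Y_n)$ to $\cS(X_{n-2}\times Y_{n-2})$ which preserves matching. For $\mathrm{SL}_2$ it is the classical Fourier transform from trace congruences to Kloosterman sums.

After $r$ steps we obtain Liu's integral, with an unwanted integration over a torus of elements $\diag(a_1,\dots,a_r,1_d,a_r',\dots,a_1')$. For spherical functions, the integrand vanishes unless
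\[
|a_r'|\le\dots\le|a_1'|\le1\le|a_1|\le\dots\le|a_r|.
\]
The last component of the Bessel or Fourier-Jacobi character adds the condition $|a_r|\le|a_r'|$. This closes the chain, and the torus integral disappears.

We also need the Hecke algebra for the pair $(n,n)$ in all characteristics. Here we borrow three ideas: the compatibility of matching with Fourier transforms \cite{J04,Zh14}, Beuzart-Plessis's argument for the unit element \cite{BP21}, and the idea of Mao and Wan \cite{MW26a,MW26b} of reaching Hecke operators through a family of transforms that act by gamma factors. Our transforms are the intertwining operators of the doubling method.

Section \ref{sec2} treats Fourier transforms in any characteristic. Section \ref{sec3} proves Theorem \ref{mainFL} for $m=n$. Section \ref{sec4} constructs the descent, and Section \ref{sec5} deduces both theorems. The appendix collects three formulae for local zeta integrals.

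\section{Matching of orbits and functions for $\U_n\times\U_n$}\label{sec2}

\subsection{Regular orbits}

Let $Z_d$ be $X_d$ or $\fx_d$. On $\fx_d\times Y_d$, regular and matching points are defined as before, and $\bt=\eta\circ T$. For $\Phi\in\cS(Z_d\times Y_d)$ and $(\xi,v)$ regular, put
\[
O(\Phi;\xi,v)=\int_{G_d}\Phi((\xi,v)g)\,\eta(g)\,dg .
\]
A \emph{family} consists of one function on each side. It is a \emph{matching family} if $\bt\cdot O$ on the linear side equals $O$ on the unitary sides at all matching points. For unramified data, $\CF$ and $h\star\CF$ denote families which are zero on the side $-$.

If $(\xi,x,y)$ is regular, $a\mapsto ay$ identifies $E[\xi]$ with $E^d$. On the linear side, $\langle ay,a'y\rangle=xa^*a'y$ is the only hermitian form for which the same triple lies on a unitary side. On a unitary side, $(E[\xi]\cap\fx_d)y$ is the only $F$-structure for which it lies on the linear side. Hence matching is a bijection from the regular linear orbits to the regular orbits of all unitary sides together.

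The above form depends continuously on the triple, and nearby hermitian forms are congruent by matrices near $1$. The action of $g$ multiplies the matrix with rows $x\xi^i$ by $g$, and the matrix with columns $\xi^iy$ by $g^{-1}$. So the action on regular points is proper, and $O(\Phi;\cdot)$ is locally constant. Therefore \emph{matching can be tested on any dense set of regular points of the linear side}. It is clearly preserved when a family is multiplied by a locally constant function of $Q(v)$ and of the characteristic polynomial of $\xi$.

We often use the following averaging. Let $H\subset G_d$ be a closed unimodular subgroup and $\Omega\subset H\backslash G_d$ a compact set. Choose $\alpha\in\cS(G_d)$ with $\int_H\alpha(hg)\,dh=1$ for $g$ above $\Omega$, and put $\Phi_\alpha=\int\alpha(g)\Phi(\,\cdot\,g)\eta(g)\,dg$. If $g\mapsto\Phi((\xi,v)g)$ is supported above $\Omega$, then
\begin{equation}\label{avg}
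O(\Phi;\xi,v)=\int_H\Phi_\alpha((\xi,v)h)\,\eta(h)\,dh .
\end{equation}

Let $b\in F^\times$. Every $v$ with $Q(v)=b$ is conjugate to $v_b=(b\,\tp e_d,e_d)$, where on a unitary side we take $\beta=\diag(\beta',b)$. The orbit of $v_b$ is closed and its stabilizer is $G_{d-1}$. Identify $\fx_d$ with $\fx_{d-1}\times Y_{d-1}\times F$ by
\begin{equation}\label{block}
X=\begin{bmatrix}X'&y\\b^{-1}x&c\end{bmatrix}.
\end{equation}
Then $(X,v_b)$ is regular if and only if $(X',x,y)$ is. Two such points match if and only if they have the same $c$ and the triples match. Moreover $T(X,v_b)=\pm b\,T(X',x,y)$, with a sign depending only on $d$. So \eqref{avg} gives:

\begin{lem}\label{aniso}
A family $\Phi$ on $\fx_d\times Y_d$ matches at the points with $Q=b$ if and only if, for every $c$, the functions $\Phi_\alpha(X,v_b)$, multiplied by $\eta(\pm b)$ on the linear side, form a matching family on $\fx_{d-1}\times Y_{d-1}$.
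\end{lem}

\subsection{Fourier transforms}

Let $\cF_Y$ and $\cF_\fx$ be the partial Fourier transforms with kernels $\psi(B(v,v'))$ and $\psi(\tr XX')$, for the self-dual measures. Let $\epsilon(Y_d)$ be the Weil index of $\psi\circ Q$. It is $1$ on the linear side. For unramified data it is $\eta(\det\beta)$ on a unitary side. In characteristic zero the next two propositions are due to W.~Zhang \cite[Theorem 4.17]{Zh14}. We give proofs which work in every characteristic and determine the constants.

\begin{prop}\label{FY}
If $\Phi$ is a matching family on $Z_d\times Y_d$, so is $\epsilon(Y_d)\cF_Y\Phi$.
\end{prop}

\begin{proof}
By density, we may fix $\xi$ on the linear side with separable characteristic polynomial. Then $A=E[\xi]\cap\fx_d$ is an \'etale $F$-algebra, and $A_E=E[\xi]$. Let $N$ be the norm of $A_E/A$ and $\eta_A=\eta\circ N_{A/F}$. Identify $Y_d$ with $A\times A$, so that the centralizer $A^\times$ of $\xi$ acts by $(x,y)a=(xa,a^{-1}y)$ and $Q=\tr_{A/F}(xy)$.

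For $\delta$ in a set of representatives of $A^\times/NA_E^\times$, the form $\tr_{A_E/E}(\delta\bar zz')$ on $A_E$ defines a unitary side containing the multiplication by $\xi$. There $Y_d=A_E$ and the centralizer is $\ker N$. The point $(\xi,z)$ matches $(\xi,x,y)$ if and only if $\delta Nz=xy\in A^\times$.

The conjugacy class of $\xi$ is closed on each side, so \eqref{avg} applies to its centralizer. One $\alpha$ serves both $\Phi$ and $\cF_Y\Phi$, and averaging commutes with $\cF_Y$. Let $\phi\in\cS(A\times A)$ be $\bt(\xi,1,1)\Phi_\alpha(\xi,\cdot)$, and let $\phi_\delta\in\cS(A_E)$ be $\Phi_\alpha(\xi,\cdot)$ on the side $\delta$. Matching above $\xi$ means that
\[
\int_{A^\times}\phi(a,u/a)\,\eta_A(a)\,d^\times a=\int_{\ker N}\phi_\delta(hz)\,dh\qquad\text{whenever }u=\delta Nz\in A^\times.
\]
Integrate against $\chi(u)\,d^\times u$, where $\chi$ is $|\cdot|_A^{1/2}$ times a unitary character. The integrals converge absolutely, so the condition is equivalent to the identity of Tate integrals
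\begin{equation}\label{mellin}
Z(\phi;\chi\eta_A,\chi)=\sum_\delta\chi(\delta)\,Z(\phi_\delta;\chi\circ N)\qquad\text{for all such }\chi,
\end{equation}
with compatible Haar measures.

Put $\chi'=|\cdot|_A\chi^{-1}$, and write Tate's functional equation as $Z(\hat\varphi;\chi')=\gamma(\chi)Z(\varphi;\chi)$. We have $\cF_Y\phi(x,y)=\hat\phi(y,x)$ and $\cF_Y\phi_\delta(z)=|\delta|_A\hat\phi_\delta(\delta\bar z)$. Let $\lambda$ be the Weil index for $\delta=1$. By \cite[\S\S1, 4]{JL70}, the Weil index for $\delta$ is $\eta_A(\delta)\lambda$, and $\gamma(\chi)\gamma(\chi\eta_A)=\lambda\gamma(\chi\circ N)$. Hence
\begin{align*}
Z(\cF_Y\phi;\chi'\eta_A,\chi')&=\gamma(\chi)\gamma(\chi\eta_A)\,Z(\phi;\chi,\chi\eta_A),\\
\chi'(\delta)\,Z(\eta_A(\delta)\lambda\cF_Y\phi_\delta;\chi'\circ N)&=\gamma(\chi)\gamma(\chi\eta_A)\,(\chi\eta_A)(\delta)\,Z(\phi_\delta;\chi\circ N).
\end{align*}
So \eqref{mellin} for $\Phi$ at $\chi\eta_A$ implies \eqref{mellin} for the transformed family at $\chi'$.
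\end{proof}

\begin{prop}\label{FX}
Let the data be unramified. If $\Phi$ is a matching family on $\fx_d\times Y_d$, so is $\cF_\fx\Phi$, once it is multiplied by $\eta(\det\beta)^{d-1}$ on the unitary sides.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By density it suffices to treat the points with $Q=b\ne0$. In Lemma \ref{aniso}, one $\alpha$ serves $\Phi$ and $\cF_\fx\Phi$, and averaging commutes with $\cF_\fx$. In the coordinates \eqref{block},
\[
\tr X_1X_2=\tr X_1'X_2'+b^{-1}B(v_1,v_2)+c_1c_2,
\]
so $\cF_\fx$ is the composite of three transforms. The first preserves matching with the factor $\eta(\det\beta')^{d-2}$, by induction. The second does so with the factor $\eta(b)^{d-1}\eta(\det\beta')$, by Proposition \ref{FY} for the character $\psi(b^{-1}\cdot)$. The third needs no factor. The product is $\eta(\det\beta)^{d-1}$.
\end{proof}

The following known result is used only for Theorem \ref{mainSM}.

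\begin{theo}[W.~Zhang, Xue]\label{zhang}
Let $\operatorname{char}F=0$. Every function in $\cS(X_n\times Y_n)$ on the linear side, and every collection of such functions on the unitary sides, is part of a matching family.
\end{theo}

\begin{proof}
The statement on $\fx_n\times Y_n$ is proved in \cite{Zh14}. It is carried to $X_n\times Y_n$ by Cayley transforms in \cite[\S5]{Xue14}; see also \cite[II]{BLX}. Multiplying $\bt$ by a constant or by a character of $\det\xi$ does not affect the statement.
\end{proof}

\section{Proof of the fundamental lemma for $\U_n\times\U_n$}\label{sec3}

In this section the data are unramified. Write $\fo_E=\fo[\tau]$, so that $\tau-\bar\tau$ is a unit. For $\lambda\in E$ of norm one, the Cayley transform
\[
\fc_\lambda(X)=\lambda(X-\bar\tau)(X-\tau)^{-1}=\lambda+\lambda(\tau-\bar\tau)(X-\tau)^{-1}
\]
identifies $\{X\in\fx_n\mid\det(X-\tau)\ne0\}$ with the \emph{chart} $\{\xi\in X_n\mid\det(\xi-\lambda)\ne0\}$. It respects regularity and matching of points.

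\subsection{The unit element}

\begin{prop}\label{unit}
The family $\CF$ on $Z_n\times Y_n$ is a matching family.
\end{prop}

\begin{proof}
For $Z_n=\fx_n$ we follow \cite{BP21} and use induction on $n$. Where $|Q|>1$, all integrals vanish. If $b$ is a unit, $G_n(\fo)$ is transitive on the integral $v$ with $Q(v)=b$. Hence Lemma \ref{aniso} applies with $\alpha=\CF$, and by induction $\CF$ matches where $|Q|=1$.

The group $\mathrm{SL}_2(F)$ acts on families through the Weil representations of the spaces $(Y_n,Q)$ \cite[\S1]{JL70}. The element $\left[\begin{smallmatrix}1&s\\&1\end{smallmatrix}\right]$ acts by $\psi(sQ)$, and the Weyl element by $\epsilon(Y_n)\cF_Y$. By Proposition \ref{FY}, the action passes to the quotient by the matching families. The class of $\CF$ is fixed by the Weyl element. By the previous paragraph, it is also fixed by the unipotent elements with $s\in\varpi^{-1}\fo$. Together these generate $\mathrm{SL}_2(F)$. So $(\psi(sQ)-1)\CF$ is a matching family for all $s\in F$, and $\CF$ matches on the dense set $Q\ne0$.

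Let $Z_n=X_n$. We may assume that $R=\fo_E[\xi]$ is finite over $\fo_E$, as otherwise all integrals vanish. Then $R$ is stable under $*$. Consider the $R$-lattices $L\subset E^n$ with
\[
y\in L\subset L_x:=\{z\in E^n\mid xRz\subset\fo_E\}.
\]
On a unitary side, $O(\CF;\xi,x,y)$ counts the self-dual ones. On the linear side, $\bt\cdot O(\CF;\xi,x,y)$ counts those with $\bar L=L$, with the sign $(-1)^{\operatorname{length}(L_x/L)}$. The same description holds on $\fx_n$, and it involves only $(R,x,y)$.

If $R$ has an idempotent $e=e^*\ne0,1$, both counts factor over $eE^n\oplus(1-e)E^n$, and we conclude by induction. Otherwise $*$ is transitive on the local factors of $R$, so there are at most two. The elements of norm one have $q+1\ge3$ residue classes, so we can choose $\lambda$ with $\xi-\lambda\in R^\times$. Then $\xi=\fc_\lambda(X)$ with $\fo_E[X]=R$, and the case of $\fx_n$ applies.
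\end{proof}

\subsection{The spherical Hecke algebra}

We work on the linear side and on the side $+$, and use the notations $\kappa$, $\varsigma$, $\ell$, $\Pi$, $\gamma_n$, $h_k$, $P$ of the appendix. Put $\nu(X)=\val\det(X-\tau)$. For $\fc=\fc_\lambda$,
\begin{equation}\label{cayley}
\begin{gathered}
\val\det(\fc X-\fc X')=\val\det(X-X')-\nu(X)-\nu(X'),\qquad\ell(\fc X)=\ell(X)+\nu(X),\\
d\xi=q^{2n\nu(X)}dX,\qquad\bt(\fc X,v)=(-1)^{(n-1)\nu(X)}\,\bt(X,v).
\end{gathered}
\end{equation}
The first formula is immediate. For the second, $\val\det D-\ell(CD^{-1})$ is the least valuation of a maximal minor of $\left[\begin{smallmatrix}C\\D\end{smallmatrix}\right]$, and this is unchanged under $\GL_{2n}(\fo_E)$. The third is the Jacobian of $\fc$, and fixes our invariant measure on $X_n$. For the fourth, $T(\fc X,v)$ is a unit times $\det(X-\tau)^{1-n}T(X,v)$.

For $0<|z|<1$, define an operator commuting with $\widetilde G_n$ by
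\[
M_zf(\xi)=\gamma_n(\varsigma z)^{-1}\int_{X_n}(\varsigma z)^{\val\det(\xi-\xi')}f(\xi')\,d\xi'.
\]
Define $\Gamma_k\in\cH$ by the following Laurent series in $z^{-1}$, which does not depend on the side:
\[
\Gamma(z)=\sum_k\Gamma_kz^{-k}=P(q^{-2n}z)\,P(z^{-1})^{-1}.
\]

\begin{lem}\label{gamma}
For $h\in\cH$, each value of $M_z(h\star\CF)$ is a rational function of $z$. The expansion at $z=\infty$ is $\sum_k(h\Gamma_k\star\CF)z^{-k}$.
\end{lem}

\begin{proof}
We first claim that, for $0<|w|<1$ and $X\in\fx_n$,
\begin{equation}\label{grass}
\int_{\fx_n}w^{\val\det(X-X')+\ell(X)+\ell(X')}q^{-2n\ell(X')}\,dX'=\int_{\fx_n}(q^{-2n}w)^{\ell(X')}\,dX'.
\end{equation}
Identify $X$ with the column span of $\left[\begin{smallmatrix}X\\1\end{smallmatrix}\right]$. Then $\fx_n$ is the open cell in the variety of $n$-planes of $F^{2n}$, or of Lagrangians of the split skew-hermitian space $E^{2n}$. The group of integral points of $\GL_{2n}$, or of $\U(n,n)$, is transitive on this variety, with invariant measure $q^{-2n\ell(X')}dX'$. The exponent of $w$ is the valuation of the determinant formed from bases of the integral points of the two planes, so it is invariant too. We may therefore replace the first plane by $\left[\begin{smallmatrix}1\\0\end{smallmatrix}\right]$. The exponent becomes $\ell(X')$, which proves the claim.

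By Proposition \ref{known} (1), the right side of \eqref{grass} is $\gamma_n(w)\Pi(q^{-2n}w)/\Pi(w^{-1})$. Put $f_w=w^{\ell}/\Pi(w)$, a function on $X_n$. By \eqref{cayley}, the claim with $w=\varsigma z$ says that
\[
M_zf_{\varsigma q^{-2n}z}=f_{\varsigma/z}.
\]
By Proposition \ref{known} (2), $f_{\varsigma w}=\sum_k(h_k\star\CF)w^k$ near $w=0$, and hence $P(w)\star f_{\varsigma w}=\CF$ as rational functions. Since $M_z$ commutes with $\cH$,
\[
M_z(h\star\CF)=M_z\bigl(hP(q^{-2n}z)\star f_{\varsigma q^{-2n}z}\bigr)=hP(q^{-2n}z)\star f_{\varsigma/z}.
\]
Expanding $f_{\varsigma/z}$ at $z=\infty$ gives the lemma.
\end{proof}

Let $\mathcal I$ be the space of $h\in\cH$ for which $(h\star\CF)\otimes\CF$ is a matching family on $X_n\times Y_n$.

\begin{lem}\label{stable}
We have $\Gamma_k\mathcal I\subset\mathcal I$ for all $k$.
\end{lem}

\begin{proof}
Let $h\in\mathcal I$. A partition of unity in the characteristic polynomial writes $(h\star\CF)\otimes\CF$ as a finite sum of matching families $\Phi$, each compactly supported in one chart. For a function $\Phi$ on that chart, put $\Phi^\flat(X,v)=\varsigma^{\nu(X)}\Phi(\fc X,v)$. By \eqref{cayley}, $\Phi$ matches at $(\fc X,v)$ if and only if $\Phi^\flat$ matches at $(X,v)$.

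Let $M_z$ act on the first variable. On both sides $\kappa^{n-1}\varsigma=(-1)^{n-1}$. So \eqref{cayley} and Proposition \ref{FE} show that $(M_z\Phi)^\flat$ is rational in $z$, with the expansion at infinity
\[
(M_z\Phi)^\flat=z^{-\nu}\sum_j\bigl((-1)^{n-1}q^nz^{-1}\bigr)^j\,\cF_\fx^{-1}\Bigl(\CF_{\{\val\det=j\}}\,\cF_\fx\bigl((q^{2n}z^{-1})^{\nu}\,\Phi^\flat\bigr)\Bigr).
\]
This formula is the same on both sides. The function $\nu$ depends only on the characteristic polynomial, and takes finitely many values on the support of $\Phi^\flat$. Hence, on a given pair of matching orbits, each coefficient of the expansion is a finite sum of functions in $\cS(\fx_n\times Y_n)$. These form matching families by Proposition \ref{FX}, as $\cF_\fx^{-1}=\cF_\fx^3$.

Now sum over the pieces $\Phi$. By Lemma \ref{gamma}, $(h\Gamma_k\star\CF)\otimes\CF$ matches at every regular point lying in all the charts used. Such points are dense.
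\end{proof}

\begin{theo}\label{nn}
We have $\mathcal I=\cH$; that is, Theorem \ref{mainFL} holds for $m=n$.
\end{theo}

\begin{proof}
The space $\mathcal I$ contains $1$ by Proposition \ref{unit}. It also contains the ideal $\mathcal J$ of those $h$ with $h\star\CF=0$ on both sides. By Lemma \ref{stable}, it suffices to show that the $\Gamma_k$ generate the algebra $\cH/\mathcal J$.

Let $h^\vee(g)=h(g^{-1})$. For the pairing $\int f_1f_2\,d\xi$, the adjoint of $h\star$ is $h^\vee\star$, and $M_z$ is its own adjoint. By Lemma \ref{gamma}, $(\Gamma_k-\Gamma_k^\vee)\star\CF$ is thus orthogonal to $\cH\star\CF$. It is real and orthogonal to itself, so $\Gamma\equiv\Gamma^\vee$ modulo $\mathcal J$.

Identify $\cH$ with the symmetric Laurent polynomials in $\alpha_1,\dots,\alpha_n$, and put $s_k=\sum_i\alpha_i^k$. The product $\alpha_1\cdots\alpha_n$ is the characteristic function of $\varpi\GL_n(\fo_E)$, so it is $1$ modulo $\mathcal J$. With $u=q^n/z$, we obtain
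\[
\Gamma=\prod_i\frac{1-q^{-1}\alpha_iu^{-1}}{1-q^{-1}\alpha_iu}\equiv(-qu)^{-n}\exp\sum_{k\ge1}\bigl(q^{-k}s_k-q^ks_{-k}\bigr)\frac{u^k}k .
\]
The same holds for $\Gamma^\vee$ with $s_k$ and $s_{-k}$ exchanged, and comparing the two gives $s_k\equiv s_{-k}$. The algebra generated by the $\Gamma_k$ modulo $\mathcal J$ therefore contains $(q^{-k}-q^k)s_k$ for all $k\ge1$. These elements generate $\cH/\mathcal J$.
\end{proof}

\section{Descent of orbital integrals}\label{sec4}

The data are again arbitrary, and $n=d+2r$ with $r\ge1$. We say that an operator \emph{preserves matching} if, after multiplication by a nonzero constant on each side, it takes matching families to matching families. For unramified data, we require the constant to be $1$ on the linear side and on the side $+$. We write $\Phi\sim\Phi'$ if two functions on one side have the same regular orbital integrals. An operator that preserves matching also preserves $\sim$: complete $\Phi-\Phi'$ by zero on the other sides.

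\subsection{Unipotent integrals}

For $f\in\cS(X_n)$ and $t\in(E^\times)^r$, put
\[
W_t^\vep f(\xi,v)=\int_{\bN_r}f([\zeta(t,\xi)]\bu)\,\Psi^\vep(\bu,v)\,d\bu .
\]
For fixed $t$, the map $(\xi,\bu)\mapsto[\zeta(t,\xi)]\bu$ is a closed embedding, by Gaussian elimination from the lower left corner. The homomorphism $\sv:\bN_r\to Y_d$ is surjective. So $W^\vep_tf$ is the partial Fourier transform of an element of $\cS(X_d\times Y_d)$, and lies in that space.

Write $f^g(\zeta)=f(g^{-1}\zeta g)$. In any rank $k\ge2$ arising from rank $k-2$, let $v_0=(\tp e_k,e_1)\in Y_k$; it satisfies $Q(v_0)=0$. Then
\begin{align}
W_t^\vep f((\xi,v)g)&=W_t^\vep f^g(\xi,v)&&(g\in G_d),\label{equiv}\\
W_{t_r}^\vep\bigl(W^0_{t'}f(\,\cdot\,,v_0)\bigr)&=W_t^\vep f&&(r\ge2,\ t=(t',t_r)).\label{trans}
\end{align}
The first follows by conjugating $\bu$ by $g$. For the second, write an element of $\bN_r$ as $\bu'\bu$, with $\bu'$ in the group $\bN_1$ of rank $d+2$ and $\bu\in\bN_{r-1}$. The term $B(\sv(\bu),v_0)$ supplies exactly the summand $j=r-1$ of $\Sigma$.

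For $\rho\in\cS(\bN_r)$, put
\[
\hat\rho^{\,\vep}(v)=\int\rho(\bu)\Psi^\vep(\bu,v)\,d\bu,\qquad f_\rho(\zeta)=\int\rho(\bu)f([\zeta]\bu^{-1})\,d\bu .
\]
By Fourier inversion, $\rho\mapsto\hat\rho^{\,\vep}$ maps $\cS(\bN_r)$ onto $\cS(Y_d)$. Since $\Psi^0(\cdot,v)$ is a character,
\begin{equation}\label{mult}
W_t^0f_\rho=\hat\rho^{\,0}\cdot W_t^0f\qquad\text{for all }t.
\end{equation}

\subsection{The descent operator}

Let $r=1$, so that $n=d+2$. Put $N=\bN_1\cap G_n$. The stabilizer of $v_0$ in $G_n$ is $NG_d$. Let $\bA_1$ be the group of elements $a=\diag(a_1,1_d,a_1')$ of $G_n$. Choose an Iwasawa decomposition $G_n=NG_d\bA_1K$, with $dg=\delta(a)^{-1}dn\,dh\,da\,dk$. For unramified data we take $K=G_n(\fo)$ on the linear side and on the side $+$. For $\Phi\in\cS(X_n\times Y_n)$, put $\Phi_g(\zeta)=\Phi((\zeta,v_0)g)$ and
\begin{equation}\label{defD}
D_t^\vep\Phi=\int_{\bA_1}\int_KW_t^\vep\Phi_{ak}\;\eta(ak)\,\delta(a)^{-1}\,dk\,da .
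\end{equation}
We have $v_0a=(a_1'\,\tp e_n,a_1^{-1}e_1)$, and the lower left entry of $[\zeta(t,\xi)]\bu a$ is $a_1/(a_1'\bar t)$. So $a_1'$, $a_1^{-1}$ and $a_1/a_1'$ are bounded on the support of the integrand. For fixed $t$ the integral is therefore a finite sum, and $D^\vep_t\Phi\in\cS(X_d\times Y_d)$.

\begin{prop}\label{step}
The operator $\mu_n(t)D_t^\vep$ preserves matching, with constants independent of $t$.
\end{prop}

\begin{proof}
If $\sv(\bu)=v=(x,y)$ and $c(\bu)=c$, then
\begin{equation}\label{uvc}
u_2u_1^{-1}=\begin{bmatrix}1&\jmath^{-1}x&\jmath^{-1}c+\theta\jmath^{-2}xy\\&1_d&\jmath^{-1}y\\&&1\end{bmatrix}.
\end{equation}
Thus $(\sv,c)$ identifies $\bN_1/N$ with $Y_d\times F$; on the linear side, surjectivity comes from that of the trace of $E/F$. By \eqref{cocycle}, the quotient measure is a multiple of $dv\,dc$. For unramified data, integral points map onto integral points, and the multiple is $1$.

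For $\bu$ above $(v,c)$, put
\[
R_c\Phi(\xi,v)=\int_N\int_{\bA_1}\int_K\Phi\bigl(([\zeta(t,\xi)]\bu,v_0)nak\bigr)\,\eta(ak)\,\delta(a)^{-1}\,dk\,da\,dn .
\]
This is an element of $\cS(X_d\times Y_d\times F)$. Up to the above multiple,
\[
D_t^\vep\Phi=\cF_Y\int_FR_c\Phi\;\psi(\vep c)\,dc .
\]
By Proposition \ref{FY}, it suffices to show that $\mu_n(t)R_c$ preserves matching, with constants independent of $t$ and $c$.

For $h\in G_d$, the element $h^{-1}\bu h$ lies above $(vh,c)$. So the Iwasawa decomposition gives
\begin{equation}\label{unfold}
O(R_c\Phi;\xi,v)=O(\Phi;[\zeta(t,\xi)]\bu,v_0).
\end{equation}
The matrix $u_1$ has determinant one and fixes $v_0$. It conjugates $[\zeta(t,\xi)]\bu$ to
\[
\zeta'=\zeta(t,\xi)u_2u_1^{-1}=\begin{bmatrix}0&0&t\\0&\xi&\jmath^{-1}\xi y\\\bar t^{-1}&(\jmath\bar t)^{-1}x&*\end{bmatrix}.
\]
By \eqref{uvc}, $\zeta'$ is the same $\GL_d(E)$-equivariant function of $(t,c,\xi,v)$ on every side. Row reduction gives
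\[
T(\zeta',v_0)=\pm\jmath^{-d}\,\bar t^{-d-1}\det\xi\cdot T(\xi,v),\qquad\det\zeta'=-t\bar t^{-1}\det\xi,
\]
with a sign depending only on $d$. The span of the vectors $\zeta'^ie_1$ contains $e_1$, $e_n$ and the $\xi^iy$ with $i\ge1$. So if two points $(\xi,v)$ are regular and match, the corresponding points on the right of \eqref{unfold} are regular and match. Finally, since $\mu(t\bar t)=1$, the last display yields
\[
\bt([\zeta(t,\xi)]\bu,v_0)=\mu(\pm\jmath^{-d})\,\mu_n(t)\,\bt(\xi,v).
\]
The constant is $1$ for unramified data.
\end{proof}

For any $r\ge1$, put $D_t^\vep=D^\vep_{t_r}D^0_{t_{r-1}}\cdots D^0_{t_1}$. Then Proposition \ref{step} holds for this operator as well.

\subsection{Removing the torus}

Let $\bA_r$ be the group of elements $a=\diag(a_1,\dots,a_r,1_d,a_r',\dots,a_1')$ of $G_n$. By \eqref{equiv} and \eqref{trans}, iterating \eqref{defD} expresses $D_t^\vep\Phi$ as an integral of $W_t^\vep\Phi_{g_r\cdots g_1}$, where $g_i$ is the variable $ak$ of the $i$-th step. For fixed $t$, each step is a finite sum. The compact variable $k_i$ commutes with the torus variables of the earlier steps. Hence
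\begin{equation}\label{closed}
D_t^\vep\Phi=\int_{\bA_r}W_t^\vep\Phi'_a\;\eta(a)\,\delta(a)^{-1}\,da,\qquad\Phi'=\int\Phi(\,\cdot\,k_r\cdots k_1)\,\eta(k_r\cdots k_1)\,dk_1\cdots dk_r,
\end{equation}
where $\delta$ is the product of the modulus characters.

Call $v\in Y_d$ \emph{relevant} if $\vep=1$, or if $\vep=0$ and $Q(v)=\beta_0$. By the \emph{spherical case} we mean that the data are unramified, $f=h\star\CF$ and $\Phi=f\otimes\CF$.

\begin{lem}\label{support}
(1) For $\Phi\in\cS(X_n\times Y_n)$, there is a compact set $\Omega\subset\bA_r$ such that $W_t^\vep\Phi_a(\xi,v)=0$ for all $a\notin\Omega$, all $t$ and $\xi$, and all relevant $v$. In the spherical case we can take $\Omega=\bA_r(\fo)$.\\
(2) For $f\in\cS(X_n)$, the functions $W_t^0f(\xi,\cdot)$ are supported in a compact subset of $Y_d$ independent of $t$ and $\xi$. In the spherical case they are supported in $Y_d(\fo)$.
\end{lem}

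\begin{proof}
Below, $C$ denotes constants depending only on $\Phi$ and the data, all equal to $1$ in the spherical case. Suppose that $W_t^\vep\Phi_a(\xi,v)\ne0$, with $v=(x,y)$. Since $v_0a$ is bounded,
\begin{equation}\label{ineq1}
|a_1'|\le C,\qquad1\le C|a_1| .
\end{equation}
Let $\widetilde K\subset\widetilde G_n$ be a compact open subgroup fixing $\Phi$ in its first variable. In the spherical case take $\widetilde K=\widetilde G_n(\fo)$. Any $\bu_0\in\bN_r\cap a\widetilde Ka^{-1}$ fixes $\Phi_a$. If in addition $\Psi^\vep(\bu\bu_0,v)=\Psi^\vep(\bu,v)\Psi^\vep(\bu_0,v)$ for all $\bu$, a change of variables forces $\Psi^\vep(\bu_0,v)=1$. By \eqref{cocycle}, this applies when $\vep=0$ or $\sv(\bu_0)=0$.

We take $\bu_0=(\bar u,u)$ on the linear side and $\bu_0=(1,u)$ on a unitary side, with $u$ in a root subgroup. Put $\psi_E(s)=\psi(\jmath(s-\bar s))$. This is a nontrivial character of $E$, of conductor $\fo_E$ for unramified data.

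First let $u$ have the entry $s\in E$ at the place $(i,i+1)$, with $i<r$. Then $\Psi^\vep(\bu_0,v)=\psi_E(s)$, and $a^{-1}ua$ has the entry $sa_{i+1}/a_i$. This gives the first of the inequalities
\begin{equation}\label{ineq2}
|a_i|\le C|a_{i+1}|,\qquad|a_{i+1}'|\le C|a_i'|\qquad(1\le i<r).
\end{equation}
On the linear side the second comes from the place $(n-i,n-i+1)$. On a unitary side it is the same as the first, since $a_i'=\bar a_i^{-1}$.

Let $\vep=1$, and let $u$ have the entry $s$ at the place $(r,n-r+1)$. Here $s\in E$ on the linear side and $s\in\jmath F$ on a unitary side, and $\Psi^1(\bu_0,v)$ is $\psi_E(s)$ or $\psi(\jmath s)$ respectively. The entry of $a^{-1}ua$ is $sa_r'/a_r$. Hence
\begin{equation}\label{ineq3}
|a_r|\le C|a_r'| .
\end{equation}

Let $\vep=0$, and let $u$ lie in the central block, with an arbitrary row $p$. Take $p'=0$ on the linear side, $p'=-\beta^{-1}\,\tp\bar p$ on the unitary side $\beta$ of rank $d$, and corner entry $\theta pp'$. Then $\Psi^0(\bu_0,v)=\psi_E(py)$, and conjugation by $a$ replaces $p$ by $p/a_r$. This gives the first of
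\begin{equation}\label{ineq4}
|a_r|\,\|y\|\le C,\qquad\|x\|\le C|a_r'|,
\end{equation}
where $\|\cdot\|$ is the maximum norm. The second follows on the linear side by using the column $p'$, and on a unitary side from $x=\tp\bar y\beta$. If $v$ is relevant, then $|\beta_0|\le\|x\|\|y\|$, and we again get \eqref{ineq3}.

The inequalities \eqref{ineq1}, \eqref{ineq2} and \eqref{ineq3} bound every $|a_i|$ and $|a_i'|$ above and below. When $C=1$ they force all of them to be $1$. This proves (1). The proof of \eqref{ineq4}, applied to $f$ with $a=1$, gives (2).
\end{proof}

\begin{prop}\label{range}
(1) For every $\Phi\in\cS(X_n\times Y_n)$, there is $f\in\cS(X_n)$ such that $D_t^\vep\Phi(\xi,v)=W_t^\vep f(\xi,v)$ for all $t$, $\xi$ and relevant $v$. For $\Phi=(h\star\CF)\otimes\CF$, we can take $f=h\star\CF$.\\
(2) For every $f\in\cS(X_n)$, there is $\Phi\in\cS(X_n\times Y_n)$ such that $D_t^\vep\Phi\sim W_t^\vep f$ for all $t$.
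\end{prop}

\begin{proof}
(1) Apply Lemma \ref{support} to $\Phi'$ in \eqref{closed}, and take $f=\int_\Omega\Phi'_a\,\eta(a)\delta(a)^{-1}da$. In the spherical case $\Phi'=\Phi$, and $\Phi_a=h\star\CF$ for $a\in\bA_r(\fo)$.

(2) We use induction on $r$. Let $K'\subset G_{d+2}$ be a compact open subgroup which fixes $f$ and on which $\eta$ is trivial. The set $v_0K'$ is compact and open in $v_0G_{d+2}$. Choose $\phi\in\cS(Y_{d+2})$ whose restriction to $v_0G_{d+2}$ is its characteristic function. Read $\phi\,W^0_{t'}f$ as $f\otimes\phi$ when $r=1$. By \eqref{equiv} and \eqref{trans},
\[
D_{t_r}^\vep(\phi\,W_{t'}^0f)=\iint\phi(v_0ak)\,W_t^\vep f^{ak}\;\eta(ak)\,\delta(a)^{-1}\,dk\,da,
\]
where $a$ and $k$ are taken in rank $d+2$.

If $\phi(v_0ak)\ne0$, then $ak=ngk'$ with $n\in N$, $g\in G_d$ and $k'\in K'$. Since $\Psi^\vep(\cdot,v)$ is right $N$-invariant,
\[
\eta(ak)W_t^\vep f^{ak}=\eta(g)W_t^\vep f^g\sim W_t^\vep f .
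\]
The integral of $\phi(v_0ak)\delta(a)^{-1}$ is finite and positive. After dividing $\phi$ by it, we have $D_{t_r}^\vep(\phi\,W^0_{t'}f)\sim W_t^\vep f$ for all $t$. This settles $r=1$.

If $r\ge2$, then $\phi\,W_{t'}^0f=W_{t'}^0f_\rho$ by \eqref{mult}, for some $\rho$ independent of $t'$. By induction there is $\Phi$ with $D^0_{t'}\Phi\sim W^0_{t'}f_\rho$ for all $t'$. Since $D_{t_r}^\vep$ preserves $\sim$, this $\Phi$ works.
\end{proof}

\section{Proof of the main theorems for $\U_n\times\U_m$}\label{sec5}

On a given side, say that $\Phi\in\cS(X_n\times Y_n)$ \emph{descends to} a test function $\varphi$ of the pair $(n,m)$ if
\[
O(D_t^\vep\Phi;\xi,v)=\cO(\varphi;t,\xi,v)
\]
wherever the right side is defined. For $r=0$ we take $D_t^\vep$ to be the identity. We prove the following statement in each of the two cases.

\begin{prop}\label{descends}
(1) For unramified data, $(h\star\CF)\otimes\CF$ descends to the test function of Theorem \ref{mainFL}.\\
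(2) For $r\ge1$, every $\Phi$ descends to some $\varphi$, and every $\varphi$ arises in this way.
\end{prop}

\subsection{Bessel periods}

Let $r\ge1$. By Proposition \ref{range}, we have to compare $O(W_t^0f;\xi,v_\circ)$ with \eqref{orbB}. By \eqref{equiv},
\begin{equation}\label{BW}
\cO(f;t,\xi,v_\circ)=\int_{G_m}W_t^0f((\xi,v_\circ)g)\,\eta(g)\,dg .
\end{equation}
The map $g\mapsto v_\circ g$ identifies $G_m\backslash G_d$ with the closed set $Q=\beta_0$. By Lemma \ref{support} (2), we can apply \eqref{avg} to $H=G_m$ with one $\alpha$ for all $t$ and $\xi$. We get
\[
O(W_t^0f;\xi,v_\circ)=\cO(f';t,\xi,v_\circ),\qquad f'=\int_{G_d}\alpha(g)f^g\,\eta(g)\,dg .
\]
In the spherical case, the integral vectors with $Q=\beta_0$ form the single orbit $v_\circ G_d(\fo)$. So we can take $\alpha=\CF$, and then $f'=f$. For $r=0$ the same argument applies to $f\otimes\CF$. This proves (1) and the first half of (2).

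Conversely, given $f$, let $K'\subset G_d$ be a compact open subgroup which fixes $f$ and on which $\eta$ is trivial. Let $\phi\in\cS(Y_d)$ restrict on $Q=\beta_0$ to a multiple of the characteristic function of $v_\circ K'$. For a suitable multiple, \eqref{BW} gives
\[
O(\phi\,W_t^0f;\xi,v_\circ)=\cO(f;t,\xi,v_\circ)
\]
for all $t$ and $\xi$. By \eqref{mult}, $\phi\,W_t^0f=W_t^0f_\rho$ for some $\rho$, and Proposition \ref{range} (2) applies to $f_\rho$.\qed

\subsection{Fourier-Jacobi periods}

For $r=0$ there is nothing to prove, so let $r\ge1$. For $f\in\cS(X_n)$ and any locally constant function $\phi$ on $Y_m$, put
\[
I_t(f,\phi)(\xi,v)=\int_{\bN_r}f([\zeta(t,\xi)]\bu)\,(\omega(\bu)\phi)(v)\,d\bu .
\]
For $\phi\in\cS(Y_m)$, conjugating $\bu$ by $g$ in \eqref{orbFJ} gives $\cO(f\otimes\phi;t,\xi,v)=O(I_t(f,\phi);\xi,v)$. For the constant function $1$, we have $I_t(f,1)=W_t^1f$ and $\omega(\rho)1=\hat\rho^{\,1}$. Since $\omega$ is a representation,
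\begin{equation}\label{FJW}
I_t(f,\hat\rho^{\,1})=I_t(f_\rho,1)=W_t^1f_\rho\qquad\text{for all }t.
\end{equation}
Every $\phi\in\cS(Y_m)$ is of the form $\hat\rho^{\,1}$. Every $f$ equals $f_\rho$ when $\rho$ is the normalized characteristic function of a small open subgroup. So the integrals \eqref{orbFJ} and the integrals $O(W^1_tf;\xi,v)$ span the same space of functions of $(t,\xi,v)$. Now (2) follows from Proposition \ref{range}.

In the spherical case, let $\rho$ be the characteristic function of $\bN_r(\fo)$. Then $f_\rho=f$. On $\bN_r(\fo)$ we have $\Psi^1(\bu,v)=\psi(B(\sv(\bu),v))$, and $\sv$ maps $\bN_r(\fo)$ onto the self-dual lattice $Y_m(\fo)$. Thus $\hat\rho^{\,1}=\CF$. So (1) follows from \eqref{FJW} and Proposition \ref{range} (1).\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{mainFL}]
By Theorem \ref{nn}, $\Phi=(h\star\CF)\otimes\CF$ is a matching family. By Proposition \ref{step}, so is $\mu_n(t)D_t^\vep\Phi$ for every $t$; the constant on the side $-$ plays no role, because the function there is zero. Proposition \ref{descends} (1) identifies its orbital integrals with those in the theorem.
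\end{proof}

\begin{proof}[Proof of Theorem \ref{mainSM}]
For $r=0$ this is \cite{Zh14,Xue14}. Let $r\ge1$, and suppose test functions are given on the linear side, or on all unitary sides. Lift them to $X_n\times Y_n$ by Proposition \ref{descends} (2). Distinct unitary sides of rank $m$ give distinct sides of rank $n$, by Witt cancellation. If the unitary functions are the given ones, we put zero on any unitary side of rank $n$ which does not arise.

By Theorem \ref{zhang}, the lifts are part of a matching family $\Phi$. By Proposition \ref{descends} (2), its new members descend to test functions of the pair $(n,m)$. By Proposition \ref{step}, constant multiples of these match the given functions.
\end{proof}

\section{Appendix: Some local zeta integrals}

The data are unramified. Put $(\kappa,\varsigma)=(1,(-1)^{n-1})$ on the linear side, and $(\kappa,\varsigma)=(-1,1)$ on the side $+$, where we take $\beta=1_n$. For $X\in\M_n(E)$, let $\ell(X)$ be the length of the $\fo_E$-module $(\fo_E^n+X\fo_E^n)/\fo_E^n$. Put
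\[
\Pi(w)=\prod_{j=0}^{n-1}\bigl(1-(\kappa q)^jw\bigr),\qquad\gamma_n(w)=\prod_{j=0}^{n-1}\frac{1-(\kappa q)^jw^{-1}}{1-q^{-1}(\kappa q)^{-j}w}.
\]
Let $h_k\in\cH$ be the characteristic function of the integral matrices whose determinant has valuation $k$. Tamagawa's identity says that $\sum_kh_kw^k=P(w)^{-1}$, where $P(w)\in\cH[w]$ has Satake transform $\prod_i(1-q^{n-1}\alpha_iw)$.

\begin{prop}\label{known}
(1) For $|w|<q^{1-2n}$,
\[
\int_{\fx_n}w^{\ell(X)}\,dX=\Pi(w)\prod_{j=0}^{n-1}\bigl(1-\kappa(\kappa q)^{n+j}w\bigr)^{-1}.
\]
(2) As power series in $w$, we have $\sum_k(h_k\star\CF)w^k=(\varsigma w)^{\ell}/\Pi(\varsigma w)$ on $X_n$.
\end{prop}

\begin{proof}
Part (1) is the Gindikin-Karpelevich formula \cite[Theorem 3.1]{Cas80} for the parabolic subgroup of type $(n,n)$ in $\GL_{2n}$, and for the Siegel parabolic subgroup of $\U(n,n)$.

On the side $+$, part (2) is the unramified computation of the doubling zeta integral \cite[\S3]{Li92}, \cite{Shi97}. That computation says that $q^{-(2s+n)\ell}$ acts on the spherical vector of an unramified representation $\pi$ by
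\[
L(s+\tfrac12,\mathrm{BC}(\pi))\Big/\prod_{j=0}^{n-1}L(2s+n-j,\eta^j),
\]
and we take $w=q^{-2s-n}$. It is an identity among Satake transforms of double cosets. By Macdonald's formula \cite[Theorem 4.2]{Cas80}, these depend on $F$ only through $q$, so the identity holds in every characteristic.

On the linear side, write $\xi=g\bar g^{-1}$ with $g\fo^n=\fo_E^n\cap gF^n$. By Galois descent, $g\fo_E^n=\fo_E^n\cap\xi\fo_E^n$, and so $\val\det g=\ell(\xi)$. For $g'\in\GL_n(F)$, the matrix $gg'$ is integral if and only if $g'$ is. Hence the value of the series at $\xi$ is
\[
\sum_k(\varsigma w)^k\int_{\GL_n(F)}h_k(gg')\,dg'=(\varsigma w)^{\ell(\xi)}\int_{\GL_n(F)\cap\M_n(\fo)}(\varsigma w)^{\val\det g'}\,dg'=\frac{(\varsigma w)^{\ell(\xi)}}{\Pi(\varsigma w)}.\qedhere
\]
\end{proof}

The last formula is the well-known functional equation of the prehomogeneous space $\fx_n$. We include a proof in order to cover all characteristics.

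\begin{prop}\label{FE}
For $\varphi\in\cS(\fx_n)$, the integral $Z(\varphi,w)=\int w^{\val\det X}\varphi(X)\,dX$, defined for $0<|w|<1$, is a rational function of $w$. It satisfies
\[
Z(\varphi,w)=\gamma_n(w)\,Z(\cF_\fx\varphi,\kappa^{n-1}q^nw^{-1}).
\]
\end{prop}

\begin{proof}
The case $n=1$ is Tate's, and we use induction on $n$. Let $\mathcal G$ be $\GL_n(F)^2$ acting by $g_1Xg_2^{-1}$ on the linear side, and $\GL_n(E)$ acting by $gXg^*$ on the side $+$. We use the coordinates \eqref{block} with $b=1$.

For rationality, scaling by $\varpi$ reduces us to the case $\varphi(0)=0$. By a partition of unity and the action of $\mathcal G$, we may then assume that $c\ne0$ on the support of $\varphi$. Now $\det X=c\det(X'-yx/c)$, and a change of variables reduces us to rank $n-1$.

Next we compute the Fourier transform of $w^{\val\det X}$ at an invertible matrix $X_1$ with coordinates $(X_1',x_1,y_1,c_1)$ and $c_1\ne0$. Write $\det X=\det X'\cdot(c-xX'^{-1}y)$. The transform in $c$ gives
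\[
\gamma_1(w)\,(q/w)^{\val c_1}\,w^{\val\det X'}\,\psi(c_1xX'^{-1}y).
\]
By Weil's formula for Gaussian integrals, the transform in $(x,y)$ replaces the last factor by
\[
(\kappa q)^{(n-1)\val c_1-\val\det X'}\,\psi(-x_1X'y_1/c_1).
\]
By induction, the transform in $X'$ then gives
\[
\gamma_1(w)\,\gamma_{n-1}\bigl(w/(\kappa q)\bigr)\,(\kappa^{n-1}q^n/w)^{\val c_1+\val\det(X_1'-y_1x_1/c_1)}=\gamma_n(w)\,(\kappa^{n-1}q^n/w)^{\val\det X_1}.
\]
By homogeneity under $\mathcal G$, this holds at all invertible $X_1$.

The difference of the two sides of the functional equation is therefore a $\mathcal G$-homogeneous distribution in $\cF_\fx\varphi$, supported on the singular matrices. These form finitely many orbits. An orbit carries such a distribution only if the character of homogeneity restricts on the stabilizer to a fixed modulus character. The stabilizer of a singular matrix contains an element which multiplies $\det$ by a non-unit, so this happens for only finitely many $w$. Being rational in $w$, the difference is zero.
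\end{proof}

\begin{thebibliography}{MW26b}\small

\bibitem[BP21]{BP21} R.~Beuzart-Plessis, A new proof of the Jacquet-Rallis fundamental lemma, \emph{Duke Math. J.} 170 (2021), 2805--2814.

\bibitem[BPC]{BPC} R.~Beuzart-Plessis and P.-H.~Chaudouard, The global Gan-Gross-Prasad conjecture for unitary groups II. From Eisenstein series to Bessel periods, \emph{Forum Math. Pi} (2025).

\bibitem[BLX]{BLX} P.~Boisseau, W.~Lu and H.~Xue, The global Gan-Gross-Prasad conjecture for Fourier-Jacobi periods on unitary groups I, II, III, arXiv:2404.07342, 2601.01727, 2601.01738.

\bibitem[Cas80]{Cas80} W.~Casselman, The unramified principal series of $p$-adic groups I. The spherical function, \emph{Compositio Math.} 40 (1980).

\bibitem[Fl91]{Fl91} Y.~Flicker, On distinguished representations, \emph{J. Reine Angew. Math.} 418 (1991).

\bibitem[J92]{J92} H.~Jacquet, Relative Kloosterman integrals for GL(3) II, \emph{Canad. J. Math.} 44 (1992).

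\bibitem[J04]{J04} H.~Jacquet, Kloosterman identities over a quadratic extension, \emph{Ann. of Math.} 160 (2004).

\bibitem[JL70]{JL70} H.~Jacquet and R.~P.~Langlands, \emph{Automorphic forms on GL(2)}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[JR11]{JR11} H.~Jacquet and S.~Rallis, On the Gross-Prasad conjecture for unitary groups, in \emph{On certain $L$-functions}, Clay Math. Proc. 13 (2011), 205--264.

\bibitem[Les23]{Les23} S.~Leslie, A fundamental lemma for the Hecke algebra: the Jacquet-Rallis case, \emph{J. Number Theory} 243 (2023).

\bibitem[Li92]{Li92} J.-S.~Li, Non-vanishing theorems for the cohomology of certain arithmetic quotients, \emph{J. Reine Angew. Math.} 428 (1992).

\bibitem[Liu14]{Liu14} Y.~Liu, Relative trace formulae toward Bessel and Fourier-Jacobi periods on unitary groups, \emph{Manuscripta Math.} 145 (2014), 1--69. Our references are to the first version of arXiv:1012.4538.

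\bibitem[Mao93]{Mao93} Z.~Mao, Relative Kloosterman integrals for GL(3) III, \emph{Canad. J. Math.} 45 (1993).

\bibitem[MW26a]{MW26a} Z.~Mao and C.~Wan, A local Fourier-transform proof of Offen's spherical transfer theorem, arXiv:2610.40819.

\bibitem[MW26b]{MW26b} Z.~Mao and C.~Wan, The unit and spherical Hecke fundamental lemmas for the Friedberg-Jacquet comparison, arXiv:2611.39863.

\bibitem[Shi97]{Shi97} G.~Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conf. Ser. in Math. 93, Amer. Math. Soc., 1997.

\bibitem[WZ24]{WZ24} X.~G.~Wang and Z.~Zhang, Relative fundamental lemmas for spherical Hecke algebras and multiplicative Hitchin fibrations: the Jacquet-Rallis case, arXiv:2408.15155.

\bibitem[Xue14]{Xue14} H.~Xue, The Gan-Gross-Prasad conjecture for $\U(n)\times\U(n)$, \emph{Adv. Math.} 262 (2014).

\bibitem[Ye89]{Ye89} Y.~Ye, Kloosterman integrals and base change for GL(2), \emph{J. Reine Angew. Math.} 400 (1989).

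\bibitem[Yun11]{Yun11} Z.~Yun, The fundamental lemma of Jacquet and Rallis, with an appendix by J.~Gordon, \emph{Duke Math. J.} 156 (2011), 167--227.

\bibitem[Zh14]{Zh14} W.~Zhang, Fourier transform and the global Gan-Gross-Prasad conjecture for unitary groups, \emph{Ann. of Math.} 180 (2014), 971--1049.

\bibitem[Zh21]{Zh21} W.~Zhang, More Arithmetic Fundamental Lemma conjectures: the case of Bessel subgroups, arXiv:2108.02086.

\end{thebibliography}

\end{document}
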